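\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cM{\mathcal M}\def\cR{\mathcal R}\def\cX{\mathcal X}
\def\Sp{\mathsf S}\def\G{\mathsf G}
\def\Ric{\operatorname{Ric}}\def\tr{\operatorname{tr}}

\begin{document}

\title{On Positive Ricci Curvature and Rational Homotopy Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Apart from $b_1=0$, no restriction is known on the rational cohomology ring of a closed manifold of positive Ricci curvature, but the rings known to occur are very special. We prove that every formal closed simply connected manifold with $b_2=b_3=b_4=0$ and signature zero has the rational homotopy type of a closed simply connected manifold of positive Ricci curvature. In particular, every rational Poincar\'e duality algebra of odd dimension that vanishes in degrees $1,\dots,4$ occurs. In odd dimensions formality can be weakened to the existence of positive weights, so the conclusion holds for Sasaki manifolds with these Betti numbers, whatever their type. The rational cohomology ring of every closed simply connected Sasaki manifold of dimension at least $17$ also occurs.
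\end{abstract}

\maketitle

\section{Introduction}

This paper shows that, outside the first few degrees and apart from the signature, positive Ricci curvature does not restrict the rational cup product. One of the main uses of positivity in Sasaki geometry is to produce metrics of positive Ricci curvature \cite{BGN,BG}. Boyer and T{\o}nnesen-Friedman \cite{BT} showed that positivity can be lost within a single Sasaki cone, and Koll\'ar \cite{Kol} showed that it restricts the topology. Behind this work lies the question of which simply connected manifolds carry positive Ricci curvature at all. We study that question up to rational homotopy equivalence. The main result is Theorem \ref{main}, and the statements in the abstract are Corollaries \ref{rings}--\ref{sasaki}.

Sha and Yang \cite{SY} proved that positive Ricci curvature does not bound the Betti numbers. Later constructions include those of Perelman \cite{Per}, Wraith \cite{Wra}, Burdick \cite{Bur} and Reiser \cite{Rei1,Rei2}, and the theorem of Crowley and Wraith \cite{CW} on highly connected manifolds. They proceed by bundles, plumbings and connected sums, and so give special cup products. For characteristic numbers see \cite{Rei2,HH}. Here we prescribe the whole ring, and indeed the rational homotopy type.

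Our manifolds are unions $W_1\cup_XW_2$. Each half has an $O(3)$-action, the two actions commute on $X$, and in general neither extends over the other half. We show that such unions have positive Ricci curvature, and that they are flexible enough to realize a given algebraic model. The second step recovers the cup product as a commutator of two symmetric twists, an idea that goes back to Milnor's plumbing pairing \cite{Mil}. We also use Browder's handle exchange \cite{Bro} and square-zero models like those of Lambrechts and Stanley \cite{LS}. The curvature computations are in Appendix A.

We do not control the diffeomorphism type, and our metrics are not claimed to be Sasakian. Remark \ref{limits} lists what remains open rationally.

\section{Weighted Models}

Manifolds are smooth, and homology and cohomology are rational unless stated otherwise. A \emph{cdga} is a $\Z$-graded commutative differential algebra over $\Q$. It is \emph{simply connected} if its cohomology in degrees $\le1$ is $\Q\cdot1$. Sullivan's cochain functor is an anti-equivalence of homotopy theories between simply connected rational spaces of finite type and simply connected cdgas with cohomology of finite type. See \cite{Sul}, and \cite[\S1.3]{Lur} for the form that allows diagrams and elements of negative degree. We write $\langle A\rangle$ for the space corresponding to $A$.

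A diagram of spaces is \emph{modelled} by a diagram of cdgas if its cochains are equivalent to that diagram. Products are modelled by tensor products, and homotopy pushouts by homotopy pullbacks. A subspace is \emph{Lagrangian} if it equals its own orthogonal complement.

A \emph{weighted Poincar\'e model} of dimension $n$ is a finite dimensional simply connected cdga $\cM$, lying in degrees $0,\dots,n$ with $\cM^0=\Q$, whose cohomology satisfies Poincar\'e duality in dimension $n$, together with a decomposition into graded subspaces
$$\cM=\bigoplus_{w\ge0}\cM_w,\qquad d\cM_w\subset\cM_w,\qquad \cM_w\cM_{w'}\subset\cM_{w+w'}.$$
Elements of $\cM_w$ are \emph{homogeneous of weight $w$}.

\begin{theorem}\label{main}
Let $\cM$ be a weighted Poincar\'e model of dimension $n\ge17$. Suppose that
\begin{enumerate}
\item $H^n(\cM)$ has positive weight;
\item $H^i(\cM)$ has weight zero for $i\le4$;
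\item either $n$ is odd, or $d=0$ and $\cM^{n/2}$ has a Lagrangian subspace spanned by homogeneous elements.
\end{enumerate}
Then $\cM$ models a closed simply connected $n$-manifold of positive Ricci curvature. The same holds for $n=15,16$ if $H^{\lfloor n/2\rfloor}(\cM)=0$.
\end{theorem}

The proof is in Section \ref{real}. We first draw the consequences.

\begin{corollary}\label{rings}
Let $H$ be a rational Poincar\'e duality algebra of dimension $n\ge5$ with $H^1=\dots=H^4=0$. If $4$ divides $n$, suppose that $H^{n/2}$ has a Lagrangian subspace. Then $H$ is the cohomology ring of a formal closed simply connected manifold of positive Ricci curvature.

Hence every formal closed simply connected manifold with $b_2=b_3=b_4=0$ and signature zero has the rational homotopy type of such a manifold.
\end{corollary}

\begin{proof}
For $n\ge17$ take $\cM=(H,0)$ with weight equal to degree. A skew form always has a Lagrangian, so (3) holds.

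For $n\le14$ there is no room for products other than the duality pairing. So $H$ is the cohomology of a sphere or of a connected sum of products of two spheres, and \cite{Wra} applies. For $n=15,16$ and $k=\lfloor n/2\rfloor$, the degrees $k$ and $n-k$ split off in the same way as summands $S^k\times S^{n-k}$. We apply Theorem \ref{main} to the rest and restore these summands by Remark \ref{sum}. Connected sums of formal manifolds are formal.

Finally, a unimodular form of signature zero has a Lagrangian.
\end{proof}

A manifold has \emph{positive weights} \cite{BMSS} if its minimal model has a weight decomposition in which all generators have positive weight.

\begin{corollary}\label{weights}
A closed simply connected manifold of odd dimension with $b_2=b_3=b_4=0$ and positive weights has the rational homotopy type of a closed simply connected manifold of positive Ricci curvature.
\end{corollary}

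\begin{proof}
In dimension $n\le15$ the manifold is formal \cite{Mi}. Otherwise divide the minimal model by the elements of degree $>n$ and by a homogeneous complement to the cocycles of degree $n$. Then apply Theorem \ref{main}.
\end{proof}

\begin{corollary}\label{sasaki}
Let $M^n$ be a closed simply connected Sasaki manifold, of any type.
\begin{enumerate}
\item If $b_2=b_3=b_4=0$, then $M$ has the rational homotopy type of a closed simply connected manifold of positive Ricci curvature.
\item If $n\ge17$, then $M$ has the rational cohomology ring of such a manifold.
\end{enumerate}
\end{corollary}

\begin{proof}
Choose a quasi-regular Sasakian structure \cite{BG}. The quotient K\"ahler orbifold $Z$ is formal, and $M$ is modelled by $H^*(Z)\otimes\Lambda(\eta)$, where $d\eta$ is the K\"ahler class \cite{BBFMT}. For (1), give $H^i(Z)$ weight $i$ and $\eta$ weight $2$, and use \cite{Mi} when $n\le15$.

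For (2), let $n=2k+1$. By hard Lefschetz, $H^{\le k}(M)$ is the image of $H^*(Z)$, hence a subalgebra. Give it weight $0$, give the square-zero ideal $H^{>k}(M)$ weight $1$, and apply Theorem \ref{main} to $(H^*(M),0)$.
\end{proof}

\section{The Spinning Construction}

Let $P$ be a compact manifold and $R\subset\partial P$ a compact submanifold of codimension zero. The \emph{spin} of the pair is
$$\Sp(P,R)=P\times S^2\ \cup\ R\times D^3 .$$
If $P$ is given a corner along $\partial R$ and $f\ge0$ is a defining function of the face $R$, this is the hypersurface $|v|^2=f(x)$ in $P\times\R^3$. Its boundary is $\Sp(\overline{\partial P\setminus R},\partial R)$.

A \emph{splitting} $G=G_+\cup_{G_0}G_-$ is a decomposition along a neat hypersurface. We say that $G_+$ is \emph{drilled from} $G$ if it is obtained by successively removing tubular neighborhoods of neat discs of codimension at least three, disjoint from $G_+\cap\partial G$.

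A splitting is \emph{good} if $G_0$ and $G_\pm$ are simply connected and both pairs $(G_\pm,G_0)$ are $2$-connected. In dimension at least six, $G_-$ is then built on $G_0$ with handles of index at least three \cite{Wal}. Reading these handles backwards shows that $G_+$ is drilled from $G$.

Consider the following data:
\begin{enumerate}
\item[(i)] a splitting $S^{n-5}=Q\cup K$ with $Q$ drilled from $S^{n-5}$;
\item[(ii)] a splitting $\partial Q=R_1\cup_\Gamma R_2$;
\item[(iii)] for $i=1,2$, a splitting $K=K_i\cup_{\Delta_i}K_i'$ with $K_i\cap\partial K=R_i$.
\end{enumerate}
Regard $S^{n-5}$ as $\partial D^{n-4}$ and put
$$G_i=\Sp(D^{n-4},K_i),\qquad\Lambda_i=\Sp(Q,R_i),\qquad\Lambda_i'=\Sp(K_i',\Delta_i),$$
so that $\partial G_i=\Lambda_i\cup\Lambda_i'$. The last datum is
\begin{enumerate}
\item[(iv)] for $i=1,2$, a splitting $G_i=B_i\cup_{Z_i}C_i$ with $B_i\cap\partial G_i=\Lambda_i$ and $B_i$ drilled from $G_i$.
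\end{enumerate}
Both $n$-manifolds $W_i=\Sp(B_i,Z_i)$ have boundary
$$X=Q\times S^2\times S^2\cup R_1\times D^3\times S^2\cup R_2\times S^2\times D^3\cup\Gamma\times D^3\times D^3,$$
where the $i$-th sphere is the one used to form $\Lambda_i$. In Appendix A we prove

\begin{theorem}\label{geom}
The closed manifold $N=W_1\cup_XW_2$ admits a metric of positive Ricci curvature.
\end{theorem}

\begin{remark}\label{sum}
For $5\le k\le n-5$ we may drill one more $(k-3)$-disc, parallel to $Z_1$, out of $B_1$. This replaces $B_1$ by $B_1\natural(S^{n-k}\times D^{k-2})$, and $N$ by $N\#(S^{n-k}\times S^k)$.
\end{remark}

The rest of this section explains how to produce such data from algebra.

\begin{lemma}\label{spin}
Suppose that $R\subset P$ is modelled by an inclusion $S\subset S\oplus I$, where $I$ is a dg ideal. Then $\Sp(P,R)$ is modelled by $S\oplus Iu$, where $|u|=3$ and $du=0$. This is natural for maps preserving both summands.
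\end{lemma}

\begin{proof}
Regard $D^3$ as a simplex and let $\Omega$ denote polynomial forms. Since $\Omega(D^3)\to\Omega(S^2)$ is onto, the spin is modelled by the strict pullback
\begin{equation}\label{big}
S\otimes\Omega(D^3)\ \oplus\ I\otimes\Omega(D^3,S^2).
\end{equation}
If $u$ is the volume form, then $S\oplus Iu$ is a quasi-isomorphic subalgebra of \eqref{big}.
\end{proof}

Next we need a rational version of Browder's splitting theorem \cite{Bro}.

\begin{proposition}\label{split}
Let $G$ be a compact simply connected manifold of dimension $m\ge9$ with $b_2(G)=0$. Let $Y=Y_+\cup_{Y_0}Y_-$ be a double mapping cylinder of simply connected rational spaces of finite type. Let $\varphi:G\to Y$ be a rational equivalence, transverse to $Y_0$ on $G$ and on $\partial G$, and let $G_0,G_\pm$ be the preimages of $Y_0,Y_\pm$. Suppose that $(Y_0,\partial G_0)$ satisfies rational Poincar\'e duality with fundamental class $\varphi_*[G_0]$.

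Then, after a homotopy relative to $\partial G$, the splitting is good and the maps $G_0\to Y_0$, $G_\pm\to Y_\pm$ are rational equivalences.
\end{proposition}

\begin{proof}
If the image of an embedded disc in $(G_-,G_0)$ compresses into $Y_0$, a homotopy of $\varphi$ transfers a neighborhood of the disc to $G_+$. This is a \emph{handle exchange}, and it works equally in the other direction. We only use discs of dimension at most $(m+1)/2$.

Since $\pi_2(Y)=0$, we can arrange that each of $G_\pm$ contains $2$-spheres generating $\pi_2(G)$. By general position all later exchanges miss them. The pairs $(Y_\pm,Y_0)$ are $2$-connected, because $H_2(Y_\pm,Y_0)=H_2(Y,Y_\mp)=0$. So any arc or $2$-disc can be exchanged.

Exchanging arcs makes $G_0$, and hence $G_\pm$, connected. A generator of $\pi_1(G_0)$ bounds an embedded disc in $G$ transverse to $G_0$. Exchanging innermost subdiscs in turn kills it, and each exchange replaces $\pi_1(G_0)$ by a quotient. Thus we can make $G_0$ simply connected. Then so are $G_\pm$, by van Kampen's theorem, and $H_2(G_\pm,G_0;\Z)=H_2(G,G_\mp;\Z)=0$. The splitting is now good.

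By duality $H_*(G_0)\to H_*(Y_0)$ is onto, and the intersection form is nondegenerate on its kernel $\mathcal K$. The Mayer--Vietoris sequence gives
$$\mathcal K_i=H_{i+1}(Y_0,G_0)=\mathcal K_i^+\oplus\mathcal K_i^-,\qquad\mathcal K_i^\pm\cong H_{i+1}(Y_\pm,G_\pm).$$
Cycles in $\mathcal K^\pm$ bound in $G_\mp$. So both summands are isotropic, and each has half the dimension of $\mathcal K$.

Suppose that $\mathcal K\ne0$ and let $i$ be its lowest degree, so $2\le i\le(m-1)/2$. Say $\mathcal K^+_i\neq0$. Apply the rational Hurewicz theorem to $(Y_0,G_0)$ and $(Y_-,G_-)$. It shows that some nonzero class of $\mathcal K_i^+$ comes from an element of $\pi_{i+1}(Y_0,G_0)$ which dies in $\pi_{i+1}(Y_-,G_-)$. This gives a map $(D^{i+1},S^i)\to(G_-,G_0)$ whose image compresses into $Y_0$.

By Hudson's theorem \cite{Hud}, a map $(D^j,S^{j-1})\to(V^m,\partial V)$ is homotopic to a smooth embedding if $m-j\ge3$, $2m\ge3(j+1)$, and $(V,\partial V)$ is $(2j-m+1)$-connected. This applies with $V=G_-\setminus\partial G$ and $j=i+1$, since $m\ge9$, $2j\le m+1$ and the splitting is good.

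Exchange the embedded disc. As $3\le j\le m-4$, the splitting stays good. The cell added to $G_+$ kills a nonzero class of $H_{i+1}(Y_+,G_+)$, so $\dim\mathcal K^+$ drops by one. After finitely many steps $\mathcal K=0$.
\end{proof}

A \emph{Poincar\'e cdga} of dimension $m$ is a finite dimensional cdga $\cR$ with a functional $\oint$ on $\cR^m$ that kills coboundaries and makes the pairing $\oint xy$ nondegenerate. A \emph{polarization} is a decomposition $\cR=L\oplus J$ into a Lagrangian dg subalgebra and a Lagrangian dg ideal with $J^2=0$. Every finite dimensional cdga $L$ gives a polarized Poincar\'e cdga of any dimension $m$: take for $J$ the dual module of $L$, shifted by $m$. For a dg subalgebra $A\subset L$ put
$$A^\circ=\{\xi\in J:\textstyle\oint\xi A=0\},\qquad \bar J=\Q^\circ .$$

\begin{lemma}\label{fill}
Let $\cR=L\oplus J$ be polarized of dimension $m\ge8$, with $L$ simply connected and $H^{\le1}(J)=0$.
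\begin{enumerate}
\item The sphere $S^{m+1}$ has a good splitting modelled by
$$L\ \subset\ \cR\ \supset\ \Q\oplus\bar J.$$
\item Let $G^{m+2}$ be compact, simply connected and rationally acyclic, with a splitting of $\partial G$ modelled as in {\rm(1)}. Let $A\subset L$ be a simply connected dg subalgebra with $H^{\le1}(A^\circ)=0$. Then the splitting extends to a good splitting of $G$ modelled by
$$A\ \subset\ A\oplus A^\circ\ \supset\ \Q\oplus A^\circ,$$
and restriction to the boundary is modelled by the inclusions.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case let $Y$ be the double mapping cylinder of the realizations.

In (1), the Mayer--Vietoris sequence shows that $Y$ is a rational $(m+1)$-sphere, whose top class is the coboundary of the top class of $\cR$. So Proposition \ref{split} applies to any rational equivalence $S^{m+1}\to Y$.

In (2), $Y$ is contractible, so the given map $\partial G\to Y$ extends over $G$. If $L'\subset\cR$ is any simply connected Lagrangian dg subalgebra, then $\cR/L'$ is the dual module of $L'$. Hence $(\langle L'\rangle,\langle\cR\rangle)$ is a rational Poincar\'e pair, and any top degree class with nonzero boundary is a fundamental class. Take $L'=A\oplus A^\circ$ and apply Proposition \ref{split}.
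\end{proof}

\section{Realizing a Weighted Model}\label{real}

We now prove Theorem \ref{main}. Let $\theta$ be the derivation of $\cM$ that multiplies each homogeneous element by its weight. Let $\int$ be a nonzero functional on $\cM^n$ that kills coboundaries. By hypothesis (1), $\int\theta x=w\int x$ with $w>0$.

Choose a homogeneous dg ideal $I$ with $I^2=0$ such that $H^*(I)$ injects onto a Lagrangian subspace of $H^*(\cM)$. For $n=2k+1$, take $\cM^{>k+1}$ together with a homogeneous complement to $d\cM^k$ in $\cM^{k+1}$. For $n=2k$, take $\cM^{>k}$ together with the given Lagrangian. Put
$$A=\cM\oplus\varepsilon I,\qquad|\varepsilon|=-1,\qquad d\varepsilon=1,$$
with $\varepsilon$ of weight zero. Then $A$ is quasi-isomorphic to $\cM/I$, so it is simply connected. Let $A_+$ be its ideal of positive weight. The hypotheses give
\begin{equation}\label{range}
H^i(A)=0\ \text{ for }i>n-9,\qquad H^i(A_+)=0\ \text{ for }i\le4 .
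\end{equation}
Extend $\int$ by zero to the rest of $A$, and let $\partial=\partial/\partial\varepsilon$. This derivation anticommutes with $d$, commutes with $\theta$, and satisfies
\begin{equation}\label{stokes}
\textstyle\int dx=\int\partial x,\qquad\partial x\,\partial y=0 .
\end{equation}

\subsection{The common boundary}
Let $F_1=A_+t_1$, where $t_1$ is a closed symbol of degree $-3$, and form the square-zero extension $L=A\oplus F_1$. The associated Poincar\'e cdga of dimension $n-7$ is
$$\cR=A\oplus F_1\oplus F_2\oplus A^\vee .$$
Here $F_2$ consists of the functionals on $L$ that vanish on $A$, and $A^\vee$ of those that vanish on $F_1$. All summands are $A$-modules. The only nonzero product among the last three is $F_1F_2\subset A^\vee$. So $F_1$ and $F_2$ play symmetric roles. Let $\bar A^\vee=A^\vee\cap\ker\oint$. By \eqref{range}, the complexes $F_1,F_2,A^\vee,\bar A^\vee$ have no cohomology in degrees $\le1$.

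Lemma \ref{fill}(1) splits the equator $S^{n-6}\subset S^{n-5}$ as $R_1\cup_\Gamma\Delta_1$. Lemma \ref{fill}(2), applied to $A\subset L$, splits one hemisphere as $Q\cup_{R_2}K_1'$. Let $K_1$ be the other hemisphere and $K=K_1\cup K_1'$. For $(i,j)=(1,2)$ the pieces have the following models, all maps being inclusions:
\begin{equation}\label{table}
\begin{gathered}
Q:A,\qquad R_1:A\oplus F_1,\qquad R_2:A\oplus F_2,\qquad\Gamma:\cR,\\
K_i:\Q,\qquad\Delta_i:\Q\oplus F_j\oplus\bar A^\vee,\qquad K_i':\Q\oplus F_j .
\end{gathered}
\end{equation}
Since $Q$, $K$ and $\partial Q$ are simply connected, $S^{n-5}=Q\cup K$ is a good splitting.

We claim that $K$ has a second splitting for which \eqref{table} holds with $(i,j)=(2,1)$. Consider the two diagrams
$$\Q\subset\Q\oplus F_2\oplus\bar A^\vee\supset\Q\oplus F_2,\qquad\Q\oplus F_1\subset\Q\oplus F_1\oplus\bar A^\vee\supset\Q .$$
Both lie in the diagram $A\oplus F_1\subset\cR\supset A\oplus F_2$, which models $\partial K$. Both contain the diagram $\Q\subset\Q\oplus\bar A^\vee\supset\Q$, and these two inclusions induce equivalences of homotopy pullbacks. So the two double mapping cylinders are equivalent under $\partial K$.

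The first is rationally equivalent to $K$. Hence $b_2(K)=0$, and the map on $\partial K$ extends to a rational equivalence from $K$ to the second. The subalgebra $\Q\oplus F_1\oplus\bar A^\vee$ is Lagrangian, so Proposition \ref{split} proves the claim. We now have the data (i)--(iii).

\subsection{The two halves}
Let $\{i,j\}=\{1,2\}$. The manifold $G_i$ is simply connected and rationally acyclic. By Lemma \ref{spin}, the splitting $\partial G_i=\Lambda_i\cup\Lambda_i'$ is modelled by
$$A\oplus F_iu_i\ \subset\ (A\oplus F_iu_i)\oplus(F_j\oplus A^\vee u_i)\ \supset\ \Q\oplus F_j\oplus\bar A^\vee u_i .$$
This has the form required in Lemma \ref{fill}, with $m=n-4$ and $J=F_j\oplus A^\vee u_i$.

Spinning again shows that $X$ is modelled by
$$\cX=A\oplus E_1\oplus E_2\oplus A',\qquad E_i=F_iu_i,\quad A'=A^\vee u_1u_2 .$$
The identification does not depend on the order of the two spins. Indeed, in either order it is the inclusion of $\cX$ into the subalgebra of $\cR\otimes\Omega(D^3)\otimes\Omega(D^3)$ given by applying \eqref{big} twice. With $\oint\xi u_1u_2=\oint\xi$, the algebra $\cX$ is a Poincar\'e cdga of dimension $n-1$. In it $A'$ is dual to $A$, and $E_2$ is dual to $E_1=A_+t$, where $t=t_1u_1$ has degree zero.

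Define maps $\theta_i:A\to E_i$ of degree zero by
$$\theta_1(x)=\theta(x)t,\qquad\textstyle\oint\theta_2(x)\,yt=\int\partial x\cdot y\quad(y\in A_+).$$
Both are derivations, because $\theta$ and $\partial$ are. Both commute with $d$. For $\theta_2$ this amounts to $\int d(\partial x\cdot y)=0$, which follows from \eqref{stokes}.

Thus the graph $A_i=(1+\theta_i)A$ is a dg subalgebra of $A\oplus E_i$, isomorphic to $A$. Its annihilator $A_i^\circ$ is isomorphic to $F_j$ as a complex. Applying Lemma \ref{fill}(2) to $A_i$ gives a good splitting $G_i=B_i\cup_{Z_i}C_i$. This is the datum (iv).

The resulting manifold $N=W_1\cup_XW_2$ is simply connected by van Kampen's theorem. It has positive Ricci curvature by Theorem \ref{geom}. By Lemma \ref{spin}, the inclusion $X\subset W_i$ is modelled by
$$L_i=A_i\oplus\bigl((E_j\oplus A')\cap A_i^\perp\bigr)\ \subset\ \cX .$$

\subsection{The homotopy type}
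It remains to prove

\begin{lemma}
The homotopy pullback of $L_1\subset\cX\supset L_2$ is quasi-isomorphic to $\cM$.
\end{lemma}

\begin{proof}
The projection $\cX\to\cX/A'$ is injective on each $L_i$. The two images span $\cX/A'$, and their intersection is the image of the cdga map $1+\theta_1+\theta_2$. That map therefore lifts to cdga maps
$$\phi_i=1+\theta_1+\theta_2+\kappa_i:A\to L_i,$$
where $\kappa_i:A\to A'$ is given by $\oint\kappa_i(x)y=-\oint\theta_j(x)\theta_i(y)$. Using \eqref{stokes} we find
\begin{align*}
\textstyle\oint(\phi_2-\phi_1)(x)\,y&=\textstyle\int\partial x\,\theta y-(-1)^{|x|}\int\theta x\,\partial y\\
&=\textstyle\int\theta(\partial x\cdot y)-\int\partial(\theta x\cdot y)\\
&=\textstyle w\int\partial x\cdot y-\int d(\theta x\cdot y).
\end{align*}
Define derivations $\kappa,\sigma:A\to A'$, of degrees $0$ and $-1$, by
$$\textstyle\oint\kappa(x)y=\int\partial x\cdot y,\qquad\oint\sigma(x)y=\int\theta x\cdot y .$$
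The computation says that
\begin{equation}\label{key}
\phi_2-\phi_1=w\kappa-d\sigma-\sigma d .
\end{equation}

The homotopy pullback $\mathcal P$ consists of the elements of $\Q[s,ds]\otimes\cX$ whose values at $s=0$ and $s=1$ lie in $L_1$ and $L_2$ respectively. Now $\kappa$ vanishes on $\cM\subset A$, and $A'$ annihilates $E_1\oplus E_2\oplus A'$. So \eqref{key} shows that
$$\Phi(x)=\phi_1(x)+s(\phi_2-\phi_1)(x)-ds\,\sigma(x)$$
is a cdga map $\cM\to\mathcal P$.

Integration over $s$ is a quasi-isomorphism from $\mathcal P$ to the cocone of the difference map $L_1\oplus L_2\to\cX$. By the first paragraph, this complex contains the cocone of $\phi_2-\phi_1:A\to A'$ as a quasi-isomorphic subcomplex. In it $\Phi(x)$ becomes $(x,-\sigma x)$.

By \eqref{key}, the shear $(x,\xi)\mapsto(x,\xi+\sigma x)$ identifies this subcomplex with the cocone of $w\kappa$, and $\Phi$ with the inclusion of $\cM$. The quotient is the cocone of $w\kappa:A/\cM\to A'$. On cohomology $\kappa$ is the Poincar\'e pairing of $H^*(I)$ with $H^*(\cM/I)$, which is perfect. Since $w\ne0$, the quotient is acyclic.
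\end{proof}

This completes the proof of Theorem \ref{main}.

\subsection{Examples}

\begin{example}
Let $\omega$ be any nonzero rational form of odd degree $e$ in $r$ variables. Apply Corollary \ref{rings} to $\Q[x_1,\dots,x_r]/\operatorname{Ann}(\omega)$ with $|x_i|=6$. Then $\omega$ is the $e$-fold cup product on $H^6$ of a $6e$-manifold of positive Ricci curvature. Likewise every alternating trilinear form occurs on $H^5$ in dimension $15$.
\end{example}

\begin{example}
Let $M$ be any closed connected oriented manifold of odd dimension, for instance a hyperbolic one. After all degrees are multiplied by five, $H^*(M)$ is the cohomology ring of a simply connected manifold of positive Ricci curvature.
\end{example}

\begin{example}
Let $M$ be any closed simply connected manifold of dimension at least $11$. Choose $q\in\{5,6\}$ so that $M\times S^q$ has odd dimension. Give a finite dimensional model of $M$ weight zero, and the class of the sphere weight one. Theorem \ref{main} realizes the rational homotopy type of $M\times S^q$.
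\end{example}

\begin{remark}\label{limits}
We do not know whether every closed simply connected manifold has the rational homotopy type of a manifold of positive Ricci curvature. In Theorem \ref{main}, hypothesis (1) makes the coefficient in \eqref{key} nonzero. Hypothesis (2) makes $R_1$ simply connected after a shift by three degrees. Hypothesis (3) provides the ideal $I$. In particular the theorem does not cover nonzero signature, or rings generated in degree two.
\end{remark}

\appendix
\section{Metrics on spun manifolds}

Here we prove Theorem \ref{geom}. Surgery in the presence of a small sphere factor is due to Sha and Yang \cite{SY}. The use of a warping function to pay for local changes of the base appears in \cite{HNW,RT}. Its use to stretch a boundary appears in \cite{PW}.

\subsection{Preliminaries}
We need the following combination of Perelman's gluing theorem \cite{Per} with \cite[Proposition 2.3 and Theorem C]{Bur}.

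\begin{theorem}[Perelman, Burdick]\label{glue}
Let $W_1,W_2$ be compact manifolds of positive Ricci curvature with totally geodesic boundary $X$. Suppose that the two induced metrics are joined by a path of metrics of positive Ricci curvature on $X$. Then $W_1\cup_XW_2$ admits positive Ricci curvature.
\end{theorem}

Let $B$ be a compact $m$-manifold. For a metric $g$ and a positive function $h$ put
$$T(g,h)=\Ric_g-2\,\nabla^2h/h .$$
This is the horizontal Ricci tensor of $g+h^2g_{S^2}$. We call $h$ a \emph{warping function} if $T(g,h)>0$. For fixed $g$, warping functions form a convex cone. We call $g$ \emph{admissible} if the boundary faces are strictly convex and there is a warping function that is smooth and positive on all of $B$.

Below, $\lambda$ and $C$ denote positive constants, and products of $1$-forms are symmetric. Under a conformal change,
\begin{multline}\label{conf}
T(e^{2\phi}g,h)=T(g,h)-(m-2)(\nabla^2\phi-d\phi^2)+4\,d\phi\,d\log h\\
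-\bigl(\Delta\phi+(m-2)|d\phi|^2+2\langle d\phi,d\log h\rangle\bigr)g .
\end{multline}

Let $\rho$ be a defining function of a strictly convex face and let $0<p<1$. If $k$ is $\rho^p$ times a smooth positive function, then near the face
\begin{equation}\label{edge}
\lambda\Bigl(\frac g\rho+\frac{d\rho^2}{\rho^2}\Bigr)\le-\frac{\nabla^2k}k\le C\Bigl(\frac g\rho+\frac{d\rho^2}{\rho^2}\Bigr).
\end{equation}
Given a smooth positive $h$, replace $\rho$ by $(1-e^{-C\rho})/C$ with $C$ large. Then $\nabla^2\rho<0$ and $\nabla^2\rho+2\,d\rho\,d\log h<0$ near the face. Let $\zeta_p$ be concave and nondecreasing, equal to $x^p$ near $0$, and constant outside a small interval. Then
\begin{equation}\label{vanish}
\nabla^2\zeta_p(\rho)\le0,\qquad T\bigl(g,h\,\zeta_p(\rho)\bigr)\ge T(g,h).
\end{equation}

Suppose now that the boundary is smooth and strictly convex. If $g$ is admissible, \eqref{vanish} gives a defining function $f$ such that $\sqrt f$ is a warping function on the interior. Conversely, given such an $f$, the function $\sqrt{f+\delta}$ is a warping function on $B$ for small $\delta>0$. Indeed,
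$$T(g,\sqrt{f+\delta})=\Ric-\frac{\nabla^2f}{f+\delta}+\frac{df^2}{2(f+\delta)^2}$$
is positive where $f+\delta$ is small, and elsewhere by continuity.

A \emph{mirror} is a neat hypersurface that is the fixed set of an involution defined near it. When a mirror is given, we require all metrics and functions to be invariant near it. We also require each positivity condition to hold both on $B$ and on the mirror, which is totally geodesic. Every construction below can be made invariantly and restricts on the mirror to the same construction. So it suffices to choose the constants to suit both dimensions.

\subsection{Drilling and corners}

\begin{lemma}\label{drill}
Let $B$ have smooth boundary and an admissible metric $g$ with warping function $h$. Let $D$ be a neat disc of codimension $c\ge3$. If there is a mirror, suppose that $D$ misses it, or lies in it with $c\ge4$. Then the complement of a tubular neighborhood of $D$ has an admissible metric. The metric and the warping function are changed only near $D$.
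\end{lemma}

\begin{proof}
Let $l=\dim D$. After a small isotopy, $D$ meets $\partial B$ orthogonally. Choose a function $\psi$ on $D$ with positive outward derivative along $\partial D$. Choose tubular coordinates $(x,z)\in D\times\R^c$ in which $\partial B$ is $\partial D\times\R^c$ and $g$ agrees along $D$ with
$$g_0=g_D+e^{2\psi}dz^2 .$$
The boundary is strictly convex for $g_0$ as well. Put $h_0(x,z)=h(x,0)$. Let $r$ equal $|z|$ near $D$, be smooth and positive off $D$, and equal $1$ away from $D$.

\emph{Step 1.} Let $\chi(r)$ vanish near $0$, equal $1$ for $r\ge\delta$, and satisfy $|r\chi'|+|r^2\chi''|\le\delta$. Put $g_\chi=(1-\chi)g_0+\chi g$ and $h_\chi=(1-\chi)h_0+\chi h$. On $r\le\delta$ we have $T(g_\chi,h_\chi)\ge-C/r$, with $C$ independent of $\delta$. The second fundamental form of $\partial B$ is within $O(\delta)$ of a convex combination of those for $g_0$ and $g$.

With $\phi=-\epsilon\log r$, formula \eqref{conf} gives
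\begin{multline*}
T\bigl(r^{-2\epsilon}g_\chi,\,r^{(l+1)\epsilon/2}h_\chi\bigr)=T(g_\chi,h_\chi)+(3-c)\nabla^2\phi-(\Delta\phi)g_\chi\\+O(\epsilon/r+\epsilon^2/r^2).
\end{multline*}
Up to $O(\epsilon/r)$, the sum of the two middle terms is diagonal. In the radial, $D$ and spherical directions its eigenvalues are $\epsilon e^{-2\psi}r^{-2}$ times $1$, $c-2$ and $2c-5$. So for small $\epsilon$ the right side is at least $T(g_\chi,h_\chi)+\lambda\epsilon/r^2-C\epsilon$. This is positive if we choose first $\epsilon$ and then $\delta$ small. The boundary stays strictly convex, since the normal derivative of $\log r$ is bounded.

\emph{Step 2.} Put $s=r^{1-\epsilon}/(1-\epsilon)$ and $\beta=\epsilon/(1-\epsilon)$. Close to $D$ the metric and warping function now have the form
\begin{equation}\label{tube}
b(s)^2g_D+e^{2\psi}\bigl(ds^2+a(s)^2g_{S^{c-1}}\bigr),\qquad h_0\,\eta(s),
\end{equation}
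with $b$ proportional to $s^{-\beta}$. We keep $b$ and alter $a$ and $\eta$. Write
$$\gamma=sa'/a,\qquad p=s\eta'/\eta,\qquad\tau=(c-1)\gamma+2p-1-l\beta,$$
and let a dot denote $d/d\log s$. If $g_D$ is flat and $\psi,h_0$ are constant, the eigenvalues of $s^2e^{2\psi}T$ are
\begin{equation}\label{three}
\begin{gathered}
(c-1)(\gamma-\gamma^2-\dot\gamma)+2(p-p^2-\dot p)-l\beta(1+\beta),\\
\beta\tau,\qquad\quad(c-2)s^2/a^2-\gamma\tau-\dot\gamma .
\end{gathered}
\end{equation}
Initially $\gamma=1$, $p=(l+1)\beta/2$ and $s/a=1+\beta$, and all three are positive.

Let $s$ decrease, and vary the exponents slowly as follows. First raise $\gamma$ slightly above $1$ and hold it there until $s/a$ is very large. Then return $\gamma$ to $1$, raise $p$ to $3/4$, and lower $\gamma$ to a slightly negative value. As $\beta$ is small, the first two expressions in \eqref{three} stay positive. The moves after the holding period take a fixed amount of $\log s$, so they change $s/a$ by a bounded factor. Hence the third expression also stays positive. Stop at $s=s_0$.

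By rescaling, this fixed profile can be inserted at arbitrarily small values of $s$. At such scales $g_D$, $\psi$ and $h_0$ become constant in the limit. So $T>0$ for \eqref{tube} itself.

Remove $\{s<s_0\}$. The new face is strictly convex, since $a'$ and $b'$ are negative there. The old face is strictly convex for every metric of the form \eqref{tube}. To round the corner, take defining functions $\rho_1,\rho_2$ with negative definite Hessians near it, and replace $\min(\rho_1,\rho_2)\ge0$ by the same inequality for a concave regularized minimum.
\end{proof}

\begin{lemma}\label{corner}
Let $B$ have an admissible metric, and let $\partial B=\partial_1\cup\partial_2$ be a splitting, symmetric near the mirror. Regard $\partial_1,\partial_2$ as faces meeting in a corner. Then there are a metric on $B$ and defining functions $f_i$ of $\partial_i$ such that
\begin{enumerate}
\item[(a)] both faces are strictly convex;
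\item[(b)] $\Ric+2P_1+2P_2>0$ in the interior, where $P_i=-\nabla^2\sqrt{f_i}/\sqrt{f_i}$;
\item[(c)] $\langle\nabla f_1,\nabla f_2\rangle<0$ on $\partial B$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first create an acute corner. Take $\rho$ as in \eqref{vanish}, with $|d\rho|=1$ on $\partial B$, and replace $h$ by $h\,\zeta_{3/4}(\rho)$. By \eqref{edge}, $T(g,h)\ge\lambda(g/\rho+d\rho^2/\rho^2)$. By \eqref{conf},
$$T(\rho^{-2\epsilon}g,h)=T(g,h)+\epsilon\bigl(\tfrac12-(m-2)\epsilon\bigr)\frac{|d\rho|^2}{\rho^2}g+O(\epsilon)\Bigl(\frac g\rho+\frac{d\rho^2}{\rho^2}\Bigr),$$
which is positive for small $\epsilon$.

Choose an eventually constant function $u$ on $[0,\infty)$ with
$$u(0)=1,\qquad u'(0)=2,\qquad0\le u'\le2,\qquad u''(y)>-\epsilon/(1+2y).$$
This is possible because $\int_0^\infty dy/(1+2y)$ diverges. Note that $u''>-\epsilon/u$. Let $y$ be the distance to $\partial_1\cap\partial_2$ in $\partial B$, extended along normal geodesics. Replace $B$ by the domain $\rho\ge\delta\,u(y/\delta)$, with the metric $\rho^{-2\epsilon}g$.

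As $\delta\to0$, the rescaled domain converges near its boundary to $\{\rho\ge u(|y|)\}$ in a Euclidean half space, with conformal factor $\rho^{-2\epsilon}$. There the principal curvatures of the faces are positive multiples of $\epsilon$ and $uu''+\epsilon(1+u'^2)$. The dihedral angle is $2\arctan\frac12<\pi/2$. So for small $\delta$ we have an admissible metric, again called $g$, with an acute corner.

Let $\rho_i$ define the faces. Put $\sqrt{f_1}=h\,\zeta_{1/2}(\rho_1)$ and $\sqrt{f_2}=\zeta_{1/2}(\rho_2)$. By \eqref{edge} and \eqref{vanish},
\begin{equation}\label{room}
\Ric+2P_1+2P_2\ge\lambda\sum_i\Bigl(\frac g{\rho_i}+\frac{d\rho_i^2}{\rho_i^2}\Bigr).
\end{equation}
Condition (c) holds near the corner, because the corner is acute.

Let $\chi(x)=x$ near $0$ and $\chi=0$ for $x\ge1$. For $\{i,j\}=\{1,2\}$, multiply $f_i$ by $\exp(-C_0\delta\,\chi(\rho_j/\delta))$. On $\partial_j$ this adds $-C_0f_i\nabla\rho_j$ to $\nabla f_i$. So (c) holds once $C_0$ is large, independently of $\delta$. The change in $P_i$ is supported in $\rho_j\le\delta$ and is bounded by
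$$C\bigl(g+d\rho_j^2/\delta+|d\rho_i||d\rho_j|/\rho_i\bigr).$$
This is $O(\delta)$ times the right side of \eqref{room}, so (b) survives for small $\delta$.
\end{proof}

\subsection{Metrics of positive Ricci curvature}

\begin{lemma}\label{cap}
Suppose that $(g,f_1,f_2)$ satisfies {\rm(a)--(c)}. There is $t_0>0$ such that the following hold for all $t_1,t_2\in(0,t_0)$.
\begin{enumerate}
\item The submanifold $Y=\{|v_1|^2=t_1^2f_1,\ |v_2|^2=t_2^2f_2\}$ of $B\times\R^3\times\R^3$ has positive Ricci curvature.
\item The hypersurface $Y_1=\{|v_1|^2=t_1^2f_1\}$ of $B\times\R^3$ has strictly convex boundary, and $\sqrt{f_2}$ is a warping function on its interior.
\end{enumerate}
Likewise, suppose that $f$ defines a smooth strictly convex boundary and $\sqrt f$ is a warping function. Then $\{|v|^2=t^2f\}$ has positive Ricci curvature for small $t$, uniformly for compact families of such $f$.
\end{lemma}

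\begin{proof}
Put $h_i=t_i\sqrt{f_i}$. Over the interior, $Y$ is the warped product
$$\bar g+h_1^2g_{S^2}+h_2^2g_{S^2},\qquad\bar g=g+dh_1^2+dh_2^2 .$$
Let $(\G^{ij})$ be the inverse of $\G_{ij}=\delta_{ij}+\langle\nabla h_i,\nabla h_j\rangle$. The Gauss equation for the graph of $(h_1,h_2)$ shows that the horizontal Ricci tensor is
\begin{equation}\label{hor}
\tr\mathrm{Rm}_g+\sum_{i,j}\G^{ij}h_ih_j\,P_i*P_j+2\sum_{i,j}\G^{ij}\frac{h_j}{h_i}P_j .
\end{equation}
The Ricci curvature along the $i$-th sphere is
\begin{equation}\label{ver}
\frac{\G^{ii}}{h_i^2}+\sum_j\G^{ij}\frac{h_j}{h_i}\tr P_j+\frac{2\G^{12}}{h_1h_2},
\end{equation}
and the mixed terms vanish. Here traces and compositions use $\bar g$, and
$$2P*P'=(\tr P)P'+(\tr P')P-PP'-P'P .$$
This is the contraction of a Kulkarni--Nomizu product, so it is nonnegative when $P,P'\ge0$. Note that $1/\G_{ii}\le\G^{ii}\le1$ and $\det\G\ge\G_{ii}$. By (c), $\G^{12}\ge0$ near $\partial B$.

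We claim that $\Ric\ge\lambda$ uniformly for small $t_1,t_2$. Consider a sequence with $t_1,t_2\to0$ and interior points converging to $x\in B$. If $x$ is interior, \eqref{hor} tends to the tensor in (b) and \eqref{ver} tends to infinity. If $x\in\partial_i$, then
$$\mu_i=\frac1{f_i\G_{ii}}=\frac1{f_i+t_i^2|\nabla f_i|^2/4}\to\infty ,$$
and by \eqref{edge}
\begin{equation}\label{lead}
\G^{ii}P_i\ge\lambda\mu_i(g+dh_i^2),\qquad\G^{ii}/h_i^2\ge\mu_i/t_i^2 .
\end{equation}
If $x$ is on the corner, every term of \eqref{hor} and \eqref{ver} is nonnegative except the bounded term $\tr\mathrm{Rm}_g$. So \eqref{lead} gives $\Ric\to\infty$.

Suppose finally that $x$ lies on $\partial_1$ only. Then $P_2$ is bounded, and
$$P_1\ge0,\qquad\tr P_1\le C/h_1^2,\qquad0\le\G^{12}\le C\mu_1h_1h_2 .$$
The only terms that can be negative contain $\mathrm{Rm}_g$ or $P_2$. In \eqref{hor}, and in \eqref{ver} for $i=1$, they are $O(1+\mu_1t_2^2)$ and are dominated by \eqref{lead}. In \eqref{ver} for $i=2$ they are $O(1)$ and are dominated by $\G^{22}/h_2^2$. Again $\Ric\to\infty$.

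This proves the claim, and (1) follows by continuity. The last assertion of the lemma has the same proof with the index $2$ omitted.

Letting $t_2\to0$ in the bound $\Ric\ge\lambda$ shows that $\sqrt{f_2}$ is a warping function on $Y_1$. The Hessian of $f_2$ on $Y_1$ is
$$\nabla^2f_2-\nu\,(2\,dv_1^2-t_1^2\nabla^2f_1),\qquad\nu=\frac{-\langle\nabla f_1,\nabla f_2\rangle}{4f_1+t_1^2|\nabla f_1|^2},$$
and $\nu>0$ on $\partial Y_1$ by (c). Near the corner the bracket is positive definite on $TY_1$, since $4f_1\,dv_1^2\ge t_1^2df_1^2$ and $\partial_1$ is strictly convex. Away from the corner, $\nu t_1^2\nabla^2f_1=O(t_1^2)$. As $\partial_2$ is strictly convex, the Hessian is negative definite on $T\partial Y_1$ in both cases. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{geom}]
Start with the round $S^{n-4}$, with $h=1$ and with the equator $S^{n-5}$ as mirror. Apply Lemma \ref{drill} to the discs that drill $Q$ out of the equator. We obtain an admissible metric on a manifold $B$ with mirror $Q$. This $B$ is the union along $Q$ of two copies of $D^{n-4}$, and $\partial B$ consists of two copies of $K$.

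Let $\partial_1$ be the union of $K_1$ in the first copy and $K_2'$ in the second. Let $\partial_2$ be the union of $K_1'$ in the first and $K_2$ in the second. Apply Lemma \ref{corner}. By Lemma \ref{cap}(1) on the mirror, $X$ has metrics $g_{t_1,t_2}$ of positive Ricci curvature for all $t_1,t_2\in(0,t_0)$. They lie in one path component of the space of such metrics.

Fix $t_1$. By Lemma \ref{cap}(2), $Y_1$ is admissible with mirror $\Lambda_1$. Its part over the first copy of $D^{n-4}$ is $G_1$. Use Lemma \ref{drill} to drill $B_1$ out of $G_1$, which does not change the metric near $\Lambda_1$. On the drilled manifold choose a defining function $f$ such that $\sqrt f$ is a warping function.

For small $t_2$ the hypersurface $|v_2|^2=t_2^2f$ has positive Ricci curvature. Its part over $B_1$ is $W_1$. The boundary $X$ is fixed by a local isometric involution, so it is totally geodesic.

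On $\Lambda_1$ both $\sqrt f$ and $\sqrt{f_2}$ are warping functions. So are their convex combinations, and the squares of these are smooth defining functions. By the last assertion of Lemma \ref{cap}, for small $t_2$ the metric on $\partial W_1$ is therefore joined to $g_{t_1,t_2}$ through metrics of positive Ricci curvature.

Exchanging the indices gives a metric on $W_2$ with the same properties. Theorem \ref{glue} finishes the proof.
\end{proof}

\end{document}
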